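\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\N{\mathbb{N}}
\newcommand\B{\mathbf{B}}
\newcommand\OO{\mathcal{O}}
\newcommand\GL{\operatorname{GL}}
\newcommand\SL{\operatorname{SL}}
\newcommand\Endo{\operatorname{End}}
\newcommand\Prob{\operatorname{Prob}}
\newcommand\fg{\mathfrak{g}}
\newcommand\fh{\mathfrak{h}}
\newcommand\fs{\mathfrak{s}}
\newcommand\fa{\mathfrak{a}}
\newcommand\fu{\mathfrak{u}}
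\newcommand\fq{\mathfrak{q}}
\newcommand\onu{\overline{\nu}}
\newcommand\ov{\overline{v}}
\newcommand\ox{\overline{x}}
\newcommand\oZ{\overline{Z}}

\begin{document}

\title[Stationary measures without moment assumptions]{Stationary probability measures on projective spaces without moment assumptions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2010]{Primary 37H15; Secondary 60J05, 60B15, 37A20}
\keywords{Stationary measures, projective space, random matrix products, algebraic hull, heavy tails}

\begin{abstract}
Let $\mu$ be a probability measure on $\GL(V)$, where $V$ is a finite-dimensional real vector space, and let $G$ be the algebraic group generated by its support. We classify the $\mu$-stationary probability measures on $P(V)$ with no moment, domination or algebraic assumption. There is a triangularizable subgroup $S<G$ such that, in every representation of $G$, the ergodic stationary measures correspond bijectively to the $G$-orbits containing a fixed point of $S$. We deduce equidistribution on these orbits, and necessary and sufficient conditions for the existence and for the uniqueness of lifts from a quotient $P(V/W)$. We compute $S$ when the diagonal blocks have a finite first moment. This extends results of Aoun and Sert, which require a finite first moment on all of $V$.
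\end{abstract}

\maketitle

\section{Introduction}

Consider a finite-dimensional real vector space $V$ and independent random elements $b_1,b_2,\ldots$ of $\GL(V)$ with common law $\mu$. We write $L_n=b_n\cdots b_1$ and $R_n=b_1\cdots b_n$. A probability measure $\nu$ on the projective space $P(V)$ is \emph{stationary} if $\mu\ast\nu=\nu$, that is, if it is invariant for the Markov chain $L_nx$. It is \emph{ergodic} if it is extremal among stationary measures. Since the work of Furstenberg \cite{furstenberg}, these measures have been a basic tool in the study of random matrix products.

When the support of $\mu$ acts semisimply, the stationary measures were classified by Guivarc'h--Raugi \cite{GR07} and Benoist--Quint \cite{BQ}. For other actions, the theory has been developed under the assumption of a \emph{finite first moment}:
\begin{equation}\label{eq.moment}
\int\log\max\{\|g\|,\|g^{-1}\|\}\,d\mu(g)<\infty .
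\end{equation}
This assumption provides Lyapunov exponents $\lambda_1(V)\geq\lambda_2(V)\geq\cdots$ and, for each stationary $\nu$, a cocycle average
$$
\alpha(\nu)=\iint\log\frac{\|gv\|}{\|v\|}\,d\mu(g)\,d\nu(\R v).
$$
The values of $\alpha$ on ergodic measures are the Furstenberg--Kifer--Hennion (FKH) exponents of $V$ \cite{FK,hennion}.

Let $W<V$ be an invariant subspace and $q:V\to V/W$ the projection. A \emph{lift} of a stationary measure $\onu$ on $P(V/W)$ is a stationary probability measure on $P(V)\setminus P(W)$ with image $\onu$. Extending \cite{AG,BB,BP}, Aoun and Sert \cite[Theorem 1.1]{AS1} proved under \eqref{eq.moment} that an ergodic $\onu$ with $\alpha(\onu)>\lambda_1(W)$ has a unique lift. They treated the expanding case in the same paper and the critical case in \cite{AS2}, which completed the classification under \eqref{eq.moment}. In particular, they showed that an orbit of the Zariski closure then carries at most one stationary measure \cite[Corollary 1.6]{AS2}.

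The purpose of this paper is to obtain the classification, and to solve the lifting problem, \emph{for every probability measure $\mu$}. Lyapunov exponents and the FKH filtration are then unavailable. Their role is taken by one algebraic subgroup, which governs all representations at once.

Throughout, $G$ is the Zariski closure in $\GL(V)$ of the semigroup generated by the support of $\mu$. It is a real algebraic group, possibly disconnected, and $U$ denotes its unipotent radical. Gothic letters denote Lie algebras. Representations are real, algebraic and finite-dimensional, and $\|g\|_Z$ is the operator norm of $g$ in a representation $Z$. We write $V_\nu$ for the subspace spanned by the support of $\nu$, and $X^S$ for the set of fixed points of a group $S$ in $X$.

\subsection{General case}

\begin{theorem}[Classification]\label{thm.main}
Let $\mu$ be any probability measure on $\GL(V)$. There is a Zariski-connected algebraic subgroup $S<G$, triangularizable over $\R$ and cocompact in its normalizer $H$, such that the following holds for every representation $Z$ of $G$ and every $G$-orbit $\OO\subset P(Z)$.
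\begin{enumerate}
\item $\OO$ carries a stationary probability measure if and only if $\OO^S\neq\emptyset$.
\item In this case the measure is unique, and $\OO^S$ is a single $H$-orbit.
\end{enumerate}
The measures so obtained are exactly the ergodic ones, so there is a bijection
$$
\{\text{ergodic stationary measures on }P(Z)\}\longleftrightarrow\{H\text{-orbits in }P(Z)^S\}.
$$
The group $S$ is unique up to conjugation in $G$.
\end{theorem}

Thus the ergodic measures are parametrized by the common eigenlines of $S$, modulo the compact group $H/S$. We write $\nu_x$ for the measure attached to $x\in P(Z)^S$. For a character $\chi:S\to\R^*$, we put $Z^\chi=\{z\in Z: sz=\chi(s)z\text{ for all }s\in S\}$.

The proof also restricts the groups that can occur. Call $\sigma\in\fg$ \emph{hyperbolic} if it is diagonalizable over $\R$, and let $\fg^{\geq0}(\sigma)$ be the sum of the eigenspaces of $\operatorname{ad}\sigma$ with non-negative eigenvalues. We show that $\fh$ always contains $\fg^{\geq0}(\sigma)$ for some hyperbolic $\sigma$ (Proposition \ref{prop.adapted}). In concrete cases this leaves few possibilities, whatever the tails of $\mu$; see \S\ref{sec.examples}.

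The next result extends the existence and uniqueness statements of \cite[Theorems 1.1 and 1.5]{AS1} and \cite[Theorem 1.5]{AS2} to arbitrary $\mu$.

\begin{theorem}[Existence and uniqueness of lifts]\label{thm.lift}
Let $\mu$ be any probability measure on $\GL(V)$, $W$ an invariant subspace and $\onu$ an ergodic stationary measure on $P(V/W)$. Write $\onu=\nu_{\R\ov}$ with $\ov\in(V/W)^\chi$. The following are equivalent.
\begin{itemize}
\item[(i)] $\onu$ has a lift.
\item[(ii)] There is an invariant subspace $W'<V$ with $q(W')=V_{\onu}$ such that, almost surely,
$$
\sup_n\frac{\|R_n\|_{W'}}{\|R_n\|_{V_{\onu}}}<\infty\qquad\text{and}\qquad\frac{\|R_n\|_{W'\cap W}}{\|R_n\|_{V_{\onu}}}\underset{n\to\infty}{\longrightarrow}0 .
$$
\item[(iii)] There is an invariant subspace $W'<V$ with $q(W')=V_{\onu}$ such that the sequence of random variables $\|R_n\|_{W'}/\|R_n\|_{V_{\onu}}$ is tight.
\item[(iv)] $\ov\in q(V^\chi)$.
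\end{itemize}
When they hold, the lift is unique if $W^\chi=\{0\}$, and there are uncountably many ergodic lifts otherwise. Moreover, $W^\chi=\{0\}$ whenever $\|R_n\|_W/\|R_n\|_{V_{\onu}}\to0$ in probability.
\end{theorem}

On each orbit, the behaviour of the random walk does not depend on the starting point.

\begin{proposition}[Equidistribution]\label{prop.equi}
In the setting of Theorem \ref{thm.main}, let $x$ be any point of $\OO$.
\begin{enumerate}
\item If $\OO$ carries a stationary probability measure $\nu$, then $(\mu^{\ast n}\ast\delta_x)_n$ is tight in $\OO$ and $\frac1n\sum_{k=1}^n\delta_{L_kx}\to\nu$ almost surely.
\item Otherwise, almost surely, $\frac1n\sum_{k=1}^n\delta_{L_kx}(K)\to0$ for every compact $K\subset\OO$.
\end{enumerate}
\end{proposition}

\subsubsection{A consequence}
Under \eqref{eq.moment}, every ergodic measure is the unique lift of a Guivarc'h--Raugi--Benoist--Quint measure living on a quotient of two FKH spaces \cite[Theorem 1.3]{AS2}. This description survives without moments, with a quotient that is defined algebraically.

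\begin{corollary}\label{cor.structure}
Let $\mu$ be any probability measure on $\GL(V)$ and $\nu$ an ergodic stationary measure on $P(V)$. Let $F$ be the smallest invariant subspace of $V_\nu$ such that $V_\nu/F$ is semisimple. Then $\nu(P(F))=0$, the image of $\nu$ in $P(V_\nu/F)$ is the unique stationary measure on a compact $G$-orbit, and $\nu$ is its unique lift to $P(V_\nu)\setminus P(F)$.
\end{corollary}

\subsection{Case of integrable diagonal blocks}
We can compute $H$, and hence $S$, under the following hypothesis. It puts no restriction on the off-diagonal blocks.
\begin{equation}\tag{M}\label{M}
\text{$\mu$ has a finite first moment on each irreducible subquotient of $V$.}
\end{equation}
Let $U_\mu$ be the intersection of the kernels of all representations of $G$ on which $\mu$ has a finite first moment. Under \eqref{M} it is a subgroup of $U$, and it is trivial exactly when \eqref{eq.moment} holds.

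\begin{theorem}[Computation of $H$]\label{thm.lyap}
Assume \eqref{M}. There is a hyperbolic element $\sigma_\mu\in\fg$ whose eigenvalues in each representation of $G/U$ are the Lyapunov exponents of $\mu$ in that representation, and such that
$$
\fh=\fg^{\geq0}(\sigma_\mu)+\fu_\mu .
$$
The group $S$ is the Zariski closure of the group generated by the exponentials of the hyperbolic and the nilpotent elements of $\fh$.
\end{theorem}

The first property determines $\sigma_\mu$ up to conjugation (Remark \ref{rk.lyap}): it is the Lyapunov vector of the random walk on $G/U$. In terms of lifts, we obtain the following. Part (3) is a sharp form of \cite[Theorem 1.1]{AS1}.

\begin{corollary}\label{cor.lyap}
Suppose that $\mu$ has a finite first moment on $W$ and on $V/W$. Let $\onu$ be an ergodic stationary measure on $P(V/W)$.
\begin{enumerate}
\item $\onu$ has a lift if and only if there is an invariant subspace $W'$, on which $\mu$ has a finite first moment, with $q(W')=V_{\onu}$ and $\lambda_1(W'\cap W)<\alpha(\onu)$. Here $\lambda_1(\{0\})=-\infty$.
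\item If $\alpha(\onu)$ is not an FKH exponent of $W$, then $\onu$ has at most one lift.
\item If $\alpha(\onu)>\lambda_1(W)$, then $\onu$ has a lift if and only if $\mu$ has a finite first moment on $q^{-1}(V_{\onu})$, and the lift is then unique.
\end{enumerate}
\end{corollary}

When \eqref{M} fails, we do not give a formula for $S$ in terms of the tails of $\mu$. For the affine group of the line, such a formula is the integral test of Goldie--Maller \cite{GM}; see Example \ref{ex.line}.

\subsubsection{Comments on earlier work and on the proofs}
The group $H$ is Zimmer's algebraic hull \cite{zimmer} of the random product, taken over the one-sided shift. Its universal property, and its use for measure-valued maps, are not new: see Bader--Furman \cite{BF} and Bader--Duchesne--L\'ecureux \cite{BDL}. Our \S\ref{subsec.hull} adapts these ideas to Furstenberg's limit measures. For simple $G$, the corresponding group is identified with a minimal parabolic subgroup in \cite{BF}. For reductive $G$, the parametrization by fixed points of a maximal triangularizable subgroup is due to Benoist--Quint \cite{BQ}.

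What we add is the structure of the hull for an arbitrary $G$. We show that some element of $H$ contracts $\fg/\fh$. The open cell attached to this element then forces uniqueness on each orbit, and no separation into contracting, expanding and critical cases is needed. The contracting element comes from limit points of $R_n/\|R_n\|$. This tool goes back to Furstenberg \cite{furstenberg} and Guivarc'h--Raugi \cite{GR85}, and it was applied to reducible actions in \cite{BB,AS1,AS2}; in particular, a bound on ratios of norms of the kind in Theorem \ref{thm.lift}(ii) appears in \cite[\S4]{BB}. In \S\ref{sec.lyap}, the gap between exponents is obtained by the method of \cite{GR85}, and the necessity of a moment by a Borel--Cantelli argument familiar from affine recursions \cite{vervaat}. The results of \cite{AS1,AS2,BQ} are not used in the proofs.

\subsection{An application to homogeneous dynamics}
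Theorem \ref{thm.main} applies to all algebraic homogeneous spaces (Theorem \ref{thm.homogeneous}). As an illustration, let $X_{k,d}$ be the space of $k$-dimensional affine subspaces of $\R^d$, and identify $\R^4$ with $\C^2$. Under \eqref{eq.moment}, alternative (a) below was proved in \cite[Corollary 1.8]{AS1}.

\begin{corollary}\label{cor.sl2}
Let $\mu$ be any Zariski-dense probability measure on the real algebraic group $\SL_2(\C)\ltimes\R^4$. Then $X_{0,4}$ and $X_{1,4}$ carry no stationary probability measure, and one of the following holds:
\begin{itemize}
\item[(a)] each of $X_{2,4}$ and $X_{3,4}$ carries exactly one;
\item[(b)] neither of them carries any.
\end{itemize}
If the linear part has a finite first moment, then (a) holds if and only if the translation part $t$ satisfies $\int\log^+\|t\|\,d\mu<\infty$.
\end{corollary}

Section \ref{sec.examples} contains examples and Section \ref{sec.prelim} the known results that we use. Theorem \ref{thm.main} is proved in Section \ref{sec.general}. Theorem \ref{thm.lift}, Corollary \ref{cor.structure} and Proposition \ref{prop.equi} are proved in Section \ref{sec.lifts}. Section \ref{sec.lyap} treats integrable diagonal blocks, and Section \ref{sec.homogeneous} homogeneous spaces.

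\section{Examples}\label{sec.examples}

In these examples we use the inclusion $\fg^{\geq0}(\sigma)\subset\fh$ and the fact that $H$ has a solvable cocompact normal subgroup.

\begin{example}[\texttt{Reductive groups}]
If $G$ is Zariski-connected and reductive, these two facts force $H$ to be a minimal parabolic subgroup. So $S$ does not depend on $\mu$, and $G/S$ is compact. Theorem \ref{thm.main} becomes the correspondence of \cite{BQ} between ergodic stationary measures and compact orbits.
\end{example}

\begin{example}[\texttt{The affine line}]\label{ex.line}
Let $G=\R^*\ltimes\R<\GL_2(\R)$ be the group of maps $x\mapsto ax+t$, and $W$ its invariant line, so that $P(\R^2)\setminus P(W)=\R$. Up to conjugation $S=H$ is $\R^*$ or $G$, and $\R$ carries a stationary measure only in the first case. Take $a,t>0$ independent with
$$
\mu(-\log a>r)=r^{-\theta},\qquad\mu(\log t>r)=r^{-\theta'}\qquad(r\geq1).
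$$
Condition (ii) of Theorem \ref{thm.lift} says that $\sum a_1\cdots a_{n-1}t_n$ converges almost surely.

If $(\theta,\theta')=(\frac13,\frac12)$, then eventually $-\log(a_1\cdots a_{n-1})\geq n^{5/2}$ and $\log t_n\leq n^{9/4}$. So the lift exists, although neither $\log a$ nor $\log t$ is integrable. If $(\theta,\theta')=(\frac12,\frac13)$, then eventually $-\log(a_1\cdots a_{n-1})\leq n^{9/4}$, while $\log t_n\geq n^3$ infinitely often. So there is no lift, although $\|R_n\|_W\to0$ faster than exponentially. Thus the second condition in (ii) does not suffice for existence.
\end{example}

\begin{example}[\texttt{Affine Grassmannians}]
Let $G=\GL_d(\R)\ltimes\R^d$ and let $Q<\GL_d(\R)$ be the upper triangular group. After conjugation, $\sigma$ is diagonal with non-increasing entries, so $Q<H$. The linear part of $H$ cannot be a larger parabolic subgroup. Hence $S=H=Q\ltimes\langle e_1,\ldots,e_j\rangle$ for some $j=j(\mu)\in\{0,\ldots,d\}$. For every Zariski-dense $\mu$, therefore, $X_{k,d}$ carries a stationary probability measure if and only if $k\geq j$. This measure is unique, and the trajectories from every starting point equidistribute almost surely.

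Suppose that the linear part has a finite first moment. By Theorem \ref{thm.lyap}, $j$ is the number of its non-negative Lyapunov exponents if $\int\log^+\|t\|\,d\mu<\infty$, and $j=d$ otherwise. For compactly supported $\mu$ this is the criterion of Benoist--Bru\`ere \cite[Theorem 1.3]{BB}.
\end{example}

\section{Preliminaries}\label{sec.prelim}

\subsection{Real algebraic groups}
An algebraic group means a Zariski-closed subgroup of a real general linear group, and $G^\circ$ is the Zariski identity component of $G$. An element of $G$ is hyperbolic if it is the exponential of a hyperbolic element of $\fg$. We use the following standard facts; see \cite{borel} and \cite[Chapter 3]{zimmer}.

\begin{enumerate}[label=(G\arabic*),leftmargin=1.2cm]
\item\label{G.orbits} Every algebraic subgroup of $G$ is the stabilizer of a line in some representation (Chevalley). Orbits in $P(Z)$ are locally closed and homeomorphic to the corresponding quotients of $G$. Orbits of a unipotent group in $Z$ are closed (Kostant--Rosenlicht).
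\item\label{G.zimmer} An algebraic group acts on the space $\Prob(P(Z))$ of probability measures with locally closed orbits and algebraic stabilizers \cite[Theorem 3.2.4, Corollary 3.2.12]{zimmer}; see also \cite{BDL}.
\item\label{G.jordan} An algebraic group $H$ contains the elliptic, hyperbolic and unipotent Jordan components of its elements. The Zariski closure $H_s$ of the group generated by its hyperbolic and unipotent elements is Zariski-connected and normal, and $H/H_s$ is compact.
\item\label{G.split} A Zariski-connected algebraic group $S$ which is triangularizable over $\R$ is so in every representation. It is the semidirect product $A\ltimes S_u$ of a split torus and its unipotent radical. An algebraic group normalizing $S$ acts on $S/S_u$ through a finite group.
\item\label{G.cell} Let $\sigma\in\fg$ be hyperbolic, let $\fg^{<0}(\sigma)$ be the sum of the negative eigenspaces of $\operatorname{ad}\sigma$, and put $N_\sigma=\exp\fg^{<0}(\sigma)$. There is a Zariski-connected algebraic subgroup $P_\sigma$ with Lie algebra $\fg^{\geq0}(\sigma)$, and $N_\sigma P_\sigma$ is Zariski-open in $G^\circ$. This is \cite[Proposition 2.1.8]{CGP}, applied to a cocharacter whose weights on $\fg$ have the same signs as those of $\sigma$; it does not require $G$ to be reductive. The image of $P_\sigma$ in $G^\circ/U$ is parabolic, so $UP_\sigma$ is cocompact in $G$.
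\end{enumerate}
Finally, a representation $Z$ of $G$ or $G^\circ$ is semisimple if and only if $U$ acts trivially on it. So $Z/\fu Z$ is its largest semisimple quotient.

\subsection{Random matrix products}
Let $\B=G^\N$, $\beta=\mu^{\otimes\N}$, and let $T(b_1,b_2,\ldots)=(b_2,b_3,\ldots)$ be the shift. A measurable map $\zeta$ from $\B$ to a $G$-space is \emph{equivariant} if $\zeta(b)=b_1\zeta(Tb)$ almost surely. Maps that agree almost surely are identified.

\begin{lemma}[Furstenberg]\label{lemma.furstenberg}
The map $\zeta\mapsto\nu=\int\zeta\,d\beta$ is a bijection from the equivariant maps $\B\to\Prob(P(Z))$ to the stationary probability measures on $P(Z)$. Almost surely $R_n\nu\to\zeta(b)$.
\end{lemma}

\begin{proof}
If $\zeta$ is equivariant, then $\nu$ is stationary and $R_n\nu$ is the conditional expectation of $\zeta(b)=R_n\zeta(T^nb)$ given $b_1,\ldots,b_n$. So $R_n\nu\to\zeta(b)$. Conversely, if $\nu$ is stationary, then the martingale $R_n\nu$ converges to an equivariant map with mean $\nu$.
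\end{proof}

We also need the following results. The first two require no moment.

\begin{enumerate}[label=(R\arabic*),leftmargin=1.2cm]
\item\label{R.breiman} If $\nu$ is an ergodic stationary measure, then $(b,x)\mapsto(Tb,b_1x)$ preserves $\beta\otimes\nu$ and is ergodic. For every $x\in P(Z)$, almost surely all limit points of $\frac1n\sum_{k=1}^n\delta_{L_kx}$ are stationary (Breiman). See \cite{BQbook}.
\item\label{R.BL} If $Z$ is strongly irreducible, that is, irreducible under $G^\circ$, and $z\in Z\setminus\{0\}$, then $\sup_n\|L_n\|_Z/\|L_nz\|<\infty$ almost surely \cite[Part A, Proposition III.3.2]{BL}.
\item\label{R.FK} If $Z$ is irreducible and $\mu$ has a finite first moment on $Z$, then every stationary measure on $P(Z)$ has cocycle average $\lambda_1(Z)$ \cite{FK,hennion}.
\item\label{R.BP} Let $(M_n)$ be a stationary ergodic sequence of matrices with $\log^+\|M_1\|$ integrable. If $\|M_n\cdots M_1\|\to0$ almost surely, then its top Lyapunov exponent is negative \cite[Lemma 3.4]{BP}.
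\end{enumerate}

\section{General case}\label{sec.general}

In this section and the next, $\mu$ is arbitrary.

\subsection{The algebraic hull behind Theorem \ref{thm.main}}\label{subsec.hull}
Consider the algebraic subgroups $H<G$ for which there is an equivariant map $\xi:\B\to G/H$. The group $G$ is one of them, so by the descending chain condition there is a minimal one. We fix such a minimal $H$, together with $\xi$, and we put $S=H_s$ as in \ref{G.jordan}. We will see at the end of the section that $H$ is the normalizer of $S$. If $m$ is an $H$-invariant point, subspace or measure, then $\xi(b)m$ is well defined.

\begin{proposition}\label{prop.hull}
Every equivariant map $\zeta:\B\to\Prob(P(Z))$ is of the form $b\mapsto\xi(b)m$ for a unique $H$-invariant $m$. Consequently
$$
m\longmapsto\nu_m:=\int\xi(b)m\,d\beta(b)
$$
is an affine bijection from the $H$-invariant to the stationary probability measures on $P(Z)$. Almost surely $R_n\nu_m\to\xi(b)m$, and $\nu_m(Y)=m(Y)$ for every $G$-invariant Borel set $Y$.
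\end{proposition}

\begin{proof}
Write $\xi(b)=g(b)H$ with $g:\B\to G$ measurable. Then $h(b)=g(b)^{-1}b_1g(Tb)$ lies in $H$, and $\zeta'(b)=g(b)^{-1}\zeta(b)$ satisfies $\zeta'(b)=h(b)\zeta'(Tb)$. So the $H$-orbit of $\zeta'(b)$ is $T$-invariant. By \ref{G.zimmer}, countably many invariant open sets separate the $H$-orbits in $\Prob(P(Z))$. Since $T$ is ergodic, $\zeta'$ takes its values almost surely in one orbit $Hm$.

Write $\zeta'(b)=k(b)m$ with $k:\B\to H$ measurable, and let $H_m$ be the stabilizer of $m$ in $H$. It is algebraic by \ref{G.zimmer}. As $k(b)^{-1}h(b)k(Tb)\in H_m$, the map $b\mapsto g(b)k(b)H_m$ is equivariant. Minimality gives $H_m=H$, and so $\zeta(b)=\xi(b)m$. The uniqueness of $m$ is clear, and the rest follows from Lemma \ref{lemma.furstenberg}.
\end{proof}

For $x\in P(Z)^S$, the set $Hx$ is an orbit of the compact group $H/S$. Let $m_x$ be its invariant probability measure, and put $\nu_x=\nu_{m_x}$. This measure is carried by $Gx$.

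\begin{lemma}\label{lemma.basic}
\begin{enumerate}
\item Every $H$-invariant probability measure on $P(Z)$ is supported in $P(Z)^S$. The ergodic stationary measures are the $\nu_x$, and $\nu_x=\nu_y$ if and only if $Hx=Hy$.
\item $S$ is triangularizable over $\R$.
\item $G=G^\circ H$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $g$ is hyperbolic or unipotent, then $g^ny$ converges for every $y\in P(Z)$. So the recurrent points of $g$ are fixed. By Poincar\'e recurrence, the support of an $H$-invariant probability measure is fixed pointwise by all such $g\in H$, hence by $S$. The extremal invariant measures of the compact group $H/S$ on $P(Z)^S$ are the $m_x$. We conclude by Proposition \ref{prop.hull}.

(2) The variety of complete flags of $V$ is a compact $G$-invariant subset of a projective space. It carries a stationary measure, hence an $H$-invariant one. By (1), $S$ fixes a flag.

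(3) The finite group $G/G^\circ$ embeds equivariantly in $P(\R^{G/G^\circ})$. It is generated by the image of the support of $\mu$, so the uniform measure is its only stationary probability measure. It therefore carries only one $H$-invariant probability measure, and $H$ is transitive on it.
\end{proof}

\subsection{Contraction}
For $x\in P(Z)^S$, let $V_x$ be the subspace spanned by $Gx$ and $E_x$ the subspace spanned by $Hx$. The action of $S$ on $E_x$ is diagonalizable. The span of the support of a stationary measure is stable under the support of $\mu$, hence under $G$. Since $\nu_x(Gx)=1$, it follows that $V_{\nu_x}=V_x$.

\begin{lemma}\label{lemma.limits}
Let $x\in P(Z)^S$. Almost surely, every limit point $\pi\in\Endo(V_x)$ of $R_n/\|R_n\|_{V_x}$ has its image in $\xi(b)E_x$. Consequently, if $F<V_x$ is $G$-invariant and $F\cap E_x=\{0\}$, then almost surely
\begin{equation}\label{eq.domination}
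\sup_n\frac{\|R_n\|_{V_x}}{\|R_n\|_{V_x/F}}<\infty\qquad\text{and}\qquad\frac{\|R_n\|_F}{\|R_n\|_{V_x/F}}\to0 .
\end{equation}
\end{lemma}

\begin{proof}
Fix $b$ such that $R_n\nu_x\to\xi(b)m_x$, and let $f$ be the distance to $P(\xi(b)E_x)$. Then $\int f(R_ny)\,d\nu_x(y)\to0$. Along the subsequence defining $\pi$ we have $R_ny\to\pi y$ for $y\notin P(\ker\pi)$. By Fatou's lemma, $f(\pi y)=0$ for $\nu_x$-almost every such $y$. So $\nu_x$ is carried by the subspace $\pi^{-1}(\xi(b)E_x)$, which must be $V_x$.

Now $\pi$ is non-zero, it preserves $F$, and its image meets $F$ trivially. Hence $\pi$ vanishes on $F$ and induces a non-zero map on $V_x/F$. As this holds for every limit point, \eqref{eq.domination} follows.
\end{proof}

By \ref{G.orbits}, we may fix a representation $Z_0$ and a line $x_0=\R v_0\in P(Z_0)$ whose stabilizer is $H$ and whose orbit $\OO_0\simeq G/H$ spans $Z_0$. The $H$-module $\fg/\fh$ embeds in $\operatorname{Hom}(x_0,Z_0/x_0)$. Therefore, for a hyperbolic $\sigma\in\fh$:
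\begin{equation}\label{eq.tangent}
\parbox{0.82\textwidth}{if $x_0$ is the eigenspace of the largest eigenvalue of $\sigma$ on $Z_0$, then all eigenvalues of $\sigma$ on $\fg/\fh$ are negative.}
\end{equation}
Write $S=A\ltimes S_u$ as in \ref{G.split}. We call $\sigma\in\fa$ \emph{adapted} if
\begin{itemize}
\item[(a)] all eigenvalues of $\sigma$ on $\fg/\fh$ are negative, that is, $\fg^{\geq0}(\sigma)\subset\fh$;
\item[(b)] $\sigma$ acts by a scalar on $E_x$, for every $Z$ and every $x\in P(Z)^S$.
\end{itemize}
The following is the key step.

\begin{proposition}\label{prop.adapted}
Adapted elements exist.
\end{proposition}

\begin{proof}
Apply Lemma \ref{lemma.limits} to $x_0$, for which $E_{x_0}=x_0$. We get $g_k\in G$ such that $g_k/\|g_k\|_{Z_0}$ converges to a rank-one map $\pi$ whose image $y$ \emph{belongs to $\OO_0$}. Since $\OO_0$ spans $Z_0$, there is $g\in G$ with $gy\not\subset\ker\pi$. Then $\pi g$ has a simple non-zero eigenvalue, with eigenline $y$, and its other eigenvalues vanish. So for large $k$, the element $\gamma_k=g_kg$ has a simple eigenvalue of strictly largest modulus, and the corresponding eigenline $y_k$ tends to $y$.

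The orbit $\OO_0$ is not contained in a hyperplane, so $y_k=\lim_j\gamma_k^jz$ for some $z\in\OO_0$. Thus $y_k$ lies in the closure of $\OO_0$. Since $\OO_0$ is open in its closure and $y_k\to y\in\OO_0$, we have $y_k\in\OO_0$ for large $k$. A conjugate $\gamma$ of $\gamma_k$ therefore has dominant eigenline $x_0$, and in particular $\gamma\in H$. Let $\exp\sigma_0$ be its hyperbolic component. Then $\sigma_0\in\fs$, and by \eqref{eq.tangent} its eigenvalues on $\fg/\fh$ are negative.

Identify $\fa$ with the Lie algebra of $S/S_u$, on which $H$ acts through a finite group. Let $\chi_1,\ldots,\chi_r$ be the diagonal characters of $S$ in a triangular form of $\fg/\fh$. They are permuted by $H$, because $\fg/\fh$ is an $H$-module. So the convex cone $\{\sigma\in\fa: d\chi_i(\sigma)<0\text{ for all }i\}$ is $H$-invariant. It contains the projection of $\sigma_0$. By averaging, it contains an $H$-fixed element $\sigma$, and this element satisfies (a). If $S$ acts on a line $x$ by $\chi$, then it acts on $hx$ by the $h$-conjugate of $\chi$, whose differential takes the same value at $\sigma$. This gives (b).
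\end{proof}

Let $\sigma$ be adapted. Then $P_\sigma<H$. By \ref{G.cell} and Lemma \ref{lemma.basic}(3),
\begin{equation}\label{eq.cell}
\Omega:=N_\sigma H\quad\text{is Zariski-open and Zariski-dense in }G .
\end{equation}
Also, $UH$ is cocompact in $G$ and $H/S$ is compact. Hence
\begin{equation}\label{eq.CUS}
G=CUS\quad\text{for some compact set }C\subset G .
\end{equation}

\subsection{Uniqueness}

\begin{lemma}\label{lemma.top}
Let $\sigma$ be adapted and $x\in P(Z)^S$. Then $E_x$ is the eigenspace of the largest eigenvalue of $\sigma$ on $V_x$. The projection $p:V_x\to E_x$ along the other eigenspaces satisfies $p(ne)=e$ for $n\in N_\sigma$ and $e\in E_x$, and it vanishes on $\fu V_x$. In particular $E_x\cap\fu V_x=\{0\}$.
\end{lemma}

\begin{proof}
Let $c$ be the scalar by which $\sigma$ acts on $E_x$, and let $V_x^-$ be the sum of its eigenspaces in $V_x$ with eigenvalues less than $c$. The group $N_\sigma$ preserves $V_x^-$, and $ne-e\in V_x^-$ for $n\in N_\sigma$ and $e\in E_x$. By \eqref{eq.cell}, $N_\sigma E_x$ spans $V_x$. So $V_x=E_x\oplus V_x^-$, which proves the first two claims.

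Since $\fu$ is normalized by $N_\sigma$, the space $\fu V_x$ is spanned by $N_\sigma\fu E_x$. It remains to see that $\fu E_x\subset V_x^-$. The ideal $\fu$ is the sum of $\fu\cap\fg^{<0}(\sigma)$ and $\fu\cap\fg^{\geq0}(\sigma)$. The first summand maps $E_x$ into $V_x^-$. The second consists of nilpotent elements of $\fh$, which lie in $\fs$. They annihilate $E_x$, since $S$ acts diagonalizably on it.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}]
Let $x=\R v$ and $y=\R w$ belong to $\OO^S$, with $w=gv$ and $g\in G$. Then $V_x=V_y$, so Lemma \ref{lemma.top} gives $E_x=E_y$ and the same projection $p$ for both points. By \eqref{eq.cell}, the sets $\Omega$ and $\Omega g$ meet. Write $nh=n'h'g$ with $n,n'\in N_\sigma$ and $h,h'\in H$. Then
$$
hv=p(nhv)=p(n'h'w)=h'w .
$$
So $\OO^S$ is empty or is a single $H$-orbit. By Lemma \ref{lemma.basic}(1), $\OO$ carries no $H$-invariant probability measure in the first case, and exactly one in the second. Proposition \ref{prop.hull} now gives (1) and (2). The description of the ergodic measures is Lemma \ref{lemma.basic}(1).

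If $g$ normalizes $S$, then $gx_0\in\OO_0^S=Hx_0=\{x_0\}$. So $H$ is the normalizer of $S$. Finally, let $S'$ be another group with the stated properties. Applying (1) to $G/S$ and $G/S'$ shows that each of $S,S'$ is contained in a conjugate of the other. Being Zariski-connected, they are conjugate.
\end{proof}

In the sequel, $\nu_S$ denotes the unique stationary probability measure on $G/S$. It is ergodic. By uniqueness, its image under $gS\mapsto gx$ is $\nu_x$ for every $x\in P(Z)^S$.

\section{Lifts and equidistribution}\label{sec.lifts}

\subsection{Lifts}
We use the notation of Theorem \ref{thm.lift} and put $\ox=\R\ov$.

\begin{lemma}\label{lemma.goodlift}
If $\ov\in q(V^\chi)$, then there is $x\in P(V)^S$ above $\ox$ with $E_x\cap W=\{0\}$.
\end{lemma}

\begin{proof}
Let $y\in P(V)^S$ lie above $\ox$. The unipotent radical of $H$ is contained in $S$, so it acts trivially on $E_y$. Hence $E_y$ is a semisimple $H$-module. Let $E$ be an $H$-invariant complement of $E_y\cap W$ in $E_y$. Then $q:E\to E_{\ox}$ is an isomorphism of $H$-modules, and we take for $x$ the preimage of $\ox$ in $E$.
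\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.lift}]
\emph{(i)$\iff$(iv), and the number of lifts.} If $m$ is $H$-invariant and carried by $P(V)\setminus P(W)$, then $q_*\nu_m=\nu_{q_*m}$. So by Proposition \ref{prop.hull}, the lifts of $\onu$ correspond to the $H$-invariant probability measures $m$ on $P(V)\setminus P(W)$ with $q_*m=m_{\ox}$. By Lemma \ref{lemma.basic}(1), these are the $H$-invariant probability measures carried by $H\mathcal{A}$, where $\mathcal{A}$ is the set of $S$-fixed points above $\ox$.

The set $\mathcal{A}$ is identified with $\{v\in V^\chi:q(v)=\ov\}$. It is either empty or an affine space directed by $W^\chi$. This proves the equivalence, and also uniqueness when $W^\chi=\{0\}$. The stabilizer $H_{\ox}$ acts affinely on $\mathcal{A}$ through the compact group $H_{\ox}/S$. Its orbits therefore lie in concentric spheres for some Euclidean metric. If $\dim\mathcal{A}>0$ there are uncountably many orbits, and they give distinct ergodic lifts.

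\emph{(iv)$\implies$(ii).} Take $x$ as in Lemma \ref{lemma.goodlift}, put $W'=V_x$, and apply \eqref{eq.domination} with $F=W'\cap W$.

\emph{(ii)$\implies$(iii)} is immediate.

\emph{(iii)$\implies$(i).} The support of $\onu$ spans $V_{\onu}$, so $\pi\mapsto\int\frac{\|\pi z\|}{\|z\|}\,d\onu(\R z)$ is a norm on $\Endo(V_{\onu})$. It is at least $2\epsilon\|\pi\|$ for some $\epsilon>0$. Hence
\begin{equation}\label{eq.epsilon}
\onu\{\R z:\|\pi z\|\geq\epsilon\|\pi\|\|z\|\}\geq\epsilon\qquad\text{for all }\pi\in\Endo(V_{\onu}).
\end{equation}
Let $j:V_{\onu}\to W'$ be a linear section of $q$. Choose $M$ such that, for each $n$, we have $\|R_n\|_{W'}\leq M\|R_n\|_{V_{\onu}}$ with probability at least $\frac12$. By \eqref{eq.epsilon}, each of the measures $\mu^{\ast n}\ast j_*\onu$ gives mass at least $\epsilon/2$ to the compact set
$$
\{\R v\in P(W'):\epsilon\|v\|\leq M\|j\|\|q(v)\|\}\subset P(V)\setminus P(W).
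$$
Take a limit point of their Ces\`aro averages in $\Prob(P(V))$, and let $\eta$ be its restriction to the invariant open set $P(V)\setminus P(W)$. Then $\eta$ is a non-zero stationary measure. All the averages project to $\onu$. For a continuous $f\geq0$ on $P(V/W)$, the function $f\circ q$, extended by zero on $P(W)$, is lower semicontinuous. Hence $q_*\eta\leq\onu$. As $\onu$ is ergodic, $q_*\eta$ is proportional to $\onu$, and the normalization of $\eta$ is a lift.

\emph{The last assertion.} Suppose that $\rho_n=\|R_n\|_W/\|R_n\|_{V_{\onu}}\to0$ in probability and that $w\in W^\chi$ is non-zero. Then $\psi(gS)=\|gw\|/\|g\ov\|$ is a well-defined positive function on $G/S$. Let $y$ have law $\nu_S$ and be independent of $b$. By \eqref{eq.epsilon}, we have $\psi(R_ny)\leq\epsilon^{-1}\rho_n\psi(y)$ with probability at least $\epsilon$. But $R_ny$ has law $\nu_S$. So $\nu_S\{\psi\leq\delta\}\geq\epsilon$ for every $\delta>0$, which is absurd.
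\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.structure}]
Write $\nu=\nu_x$, so that $V_\nu=V_x$ and $F=\fu V_x$. By Lemma \ref{lemma.top}, $E_x\cap F=\{0\}$. In particular $Gx$ avoids $P(F)$. The image of $x$ in $P(V_x/F)$ is fixed by $US$, so its orbit is compact by \eqref{eq.CUS}. That orbit carries a unique stationary measure by Theorem \ref{thm.main}. The lift is unique by \eqref{eq.domination} and the last assertion of Theorem \ref{thm.lift}.
\end{proof}

\subsection{Equidistribution}
Let $\oZ_0=Z_0/\fu Z_0$, and write $z\mapsto\overline z$ for the projection. By Lemma \ref{lemma.top} we have $\ov_0\neq0$. So $\varphi(\R z)=\|z\|/\|\overline z\|$ is a continuous function on $\OO_0$.

\begin{lemma}\label{lemma.height}
The representation $\oZ_0$ is strongly irreducible, $\varphi$ is proper on $\OO_0$, and almost surely
\begin{equation}\label{eq.bounded}
\sup_n\|R_n\|_{Z_0}/\|R_n\|_{\oZ_0}<\infty .
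\end{equation}
\end{lemma}

\begin{proof}
Decompose $\oZ_0$ into irreducible $G^\circ$-modules. The top eigenspace of an adapted element is the line $\R\ov_0$, so this line lies in one summand. By Lemma \ref{lemma.basic}(3), $G^\circ\ov_0$ spans $\oZ_0$. So there is only one summand.

By \eqref{eq.CUS}, $\OO_0=CUx_0$. Elements of $C$ change $\varphi$ by a bounded factor, and $\varphi(ux_0)=\|uv_0\|/\|\ov_0\|$ for $u\in U$. Since $Uv_0$ is closed in $Z_0$, the sublevel sets of $\varphi$ are compact. Finally, \eqref{eq.bounded} is a case of \eqref{eq.domination}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.equi}]
(1) We first prove tightness in $\OO_0$. Let $y=\R z\in\OO_0$ with $\|z\|=1$. Then
\begin{equation}\label{eq.height}
\varphi(L_ny)\leq D\,\frac{\|L_n\|_{Z_0}}{\|L_n\|_{\oZ_0}},\qquad\text{where }D=\sup_n\frac{\|L_n\|_{\oZ_0}}{\|L_n\overline z\|}.
\end{equation}
By \ref{R.BL}, $D$ is finite almost surely. Since $L_n$ and $R_n$ have the same law, Lemma \ref{lemma.height} shows that the laws of $L_ny$ are tight in $\OO_0$.

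By \ref{R.breiman} and Birkhoff's theorem, for $\nu_{x_0}$-almost every $y'$, the empirical measures of $(L_ny')_n$ are almost surely tight in $\OO_0$. These lines $y'$ span $Z_0$, so we can choose among them $y_1,\ldots,y_d$ with $Z_0=y_1\oplus\cdots\oplus y_d$. For a constant $c$ depending only on this choice,
$$
\|L_n\|_{Z_0}\leq c\,\|L_n\|_{\oZ_0}\max_i\varphi(L_ny_i).
$$
With \eqref{eq.height}, this gives $\varphi(L_ny)\leq cD\max_i\varphi(L_ny_i)$. So the empirical measures of $(L_ny)_n$ are almost surely tight in $\OO_0$.

Now write $x=gx'$ with $x'\in\OO^S$, and take $y=gx_0$. Every compact subset of $\OO_0$ lies in $Kx_0$ for some compact $K\subset G$. If $L_ny\in Kx_0$, then $L_ng\in KH$, so $L_nx$ lies in the compact set $KHx'\subset\OO$. Both tightness statements therefore pass from $y$ to $x$. By \ref{R.breiman}, almost surely every limit point of the empirical measures of $(L_nx)_n$ is a stationary probability measure carried by $\OO$. It equals $\nu$ by Theorem \ref{thm.main}.

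(2) Here every stationary measure on $P(Z)$ gives $\OO$ mass zero, since its restriction to $\OO$ is stationary. The claim follows from \ref{R.breiman}, because $K$ is closed in $P(Z)$.
\end{proof}

\section{Case of integrable diagonal blocks}\label{sec.lyap}

In this section we assume \eqref{M}. We call a representation \emph{integrable} if $\mu$ has a finite first moment on it, and we write $|g|_Z=\log\max\{\|g\|_Z,\|g^{-1}\|_Z\}$.

The semisimplification $V^{ss}$ of $V$ is integrable and has kernel $U$. By the descending chain condition, some integrable representation $\rho$ containing $V^{ss}$ has kernel $U_\mu$. It embeds the algebraic group $G/U_\mu$. So the coefficients of any representation of $G/U_\mu$ are polynomials in those of $\rho(g)^{\pm1}$. Hence
\begin{equation}\label{eq.integrable}
Z\text{ is integrable}\iff U_\mu\text{ acts trivially on }Z .
\end{equation}

\subsection{The Lyapunov vector}

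\begin{lemma}\label{lemma.vector}
There is $\sigma_\mu\in\fa$ such that, for every integrable representation $Z$:
\begin{enumerate}
\item the Lyapunov exponents of $\mu$ on $Z$ are the eigenvalues of $\sigma_\mu$, with multiplicities;
\item for $x\in P(Z)^S$, the eigenvalue of $\sigma_\mu$ on the line $x$ is $\alpha(\nu_x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq.CUS} there is a Borel section $s:G/S\to G$ of the form $s(y)=k(y)u(y)$, with $k(y)\in C$ and $u(y)\in U$. Put $c(g,y)=s(gy)^{-1}gs(y)\in S$. Let $\ell:S\to\fa$ be the homomorphism such that $\log|\chi|=d\chi\circ\ell$ for every character $\chi$ of $S$.

The group $U$ acts trivially on the irreducible subquotients of $Z$, and $S$ is triangularizable on each of them. So $US$ is triangular in some basis of $Z$. Let $\chi_i$ be the diagonal characters. The cocycle
\begin{equation}\label{eq.triangular}
k(gy)^{-1}g\,k(y)=u(gy)\,c(g,y)\,u(y)^{-1}
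\end{equation}
is triangular, with diagonal entries $\chi_i(c(g,y))$. Thus $|d\chi_i(\ell(c(g,y)))|\leq|g|_Z+O(1)$. For $Z=V^{ss}$ the $d\chi_i$ span $\fa^*$. So we may define
$$
\sigma_\mu=\iint\ell(c(g,y))\,d\mu(g)\,d\nu_S(y).
$$
As $k$ is bounded, the exponents of $\mu$ on $Z$ are those of the cocycle \eqref{eq.triangular} over the ergodic system $(\B\times G/S,\beta\otimes\nu_S)$. The exponents of an integrable triangular cocycle are the means of the logarithms of the moduli of its diagonal entries (see \cite{arnold}). Here these means are the $d\chi_i(\sigma_\mu)$, which proves (1).

For (2), let $x=\R v$ with $v\in Z^\chi$, and put $f(y)=\log\|s(y)v\|$. Then
$$
\log\frac{\|gs(y)v\|}{\|s(y)v\|}=d\chi(\ell(c(g,y)))+f(gy)-f(y).
$$
With respect to $\mu\otimes\nu_S$, the left side has integral $\alpha(\nu_x)$, and the first term on the right has integral $d\chi(\sigma_\mu)$. The coboundary $f(gy)-f(y)$ is therefore integrable. Its integral is zero, because its Birkhoff averages tend to $0$ in probability.
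\end{proof}

\begin{remark}\label{rk.lyap}
A hyperbolic element is determined up to conjugation by its eigenvalues in the representations of $G/U$. Indeed, let $\sigma,\sigma'$ have the same eigenvalues, and conjugate them into one closed Weyl chamber of a Levi factor. The finite group $\Phi=G/G^\circ$ acts on this chamber. If $\omega$ is the highest restricted weight of an irreducible representation of $G^\circ$, then the largest eigenvalue of $\sigma$ in the induced representation of $G$ is $\max_{\phi\in\Phi}\omega(\phi\sigma)$. The rays through such weights are dense in the dominant cone. So the piecewise linear functions of $\omega$ defined by $\sigma$ and $\sigma'$ agree on that cone. Comparing their gradients at a generic point gives $\sigma'\in\Phi\sigma$.
\end{remark}

\subsection{Computation of the hull}

\begin{proposition}\label{prop.lower}
The group $U_\mu$ is contained in $S$, every space $V_x$ is integrable, and $\sigma_\mu$ is adapted.
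\end{proposition}

\begin{proof}
The representations $\oZ_0$ and $\det Z_0$ are trivial on $U$, hence integrable. On $Z_0$ we have $\|g^{-1}\|\leq\|g\|^{\dim Z_0-1}/|\det g|$ for a Euclidean norm. With \eqref{eq.bounded}, this gives $|R_n|_{Z_0}=O(n)$ almost surely. Since $b_n=R_{n-1}^{-1}R_n$, we get $|b_n|_{Z_0}=O(n)$ almost surely. The $b_n$ are independent, so the second Borel--Cantelli lemma shows that $Z_0$ is integrable.

Thus $U_\mu$ fixes $x_0$. It is a unipotent subgroup of $H$, so it lies in $S$ and fixes every eigenvector of $S$. As $U_\mu$ is normal in $G$, it acts trivially on each $V_x$. By \eqref{eq.integrable}, $V_x$ is integrable. Lemma \ref{lemma.vector}(2) now shows that $\sigma_\mu$ acts on each line $hx$, $h\in H$, by $\alpha(\nu_{hx})=\alpha(\nu_x)$. This is condition (b).

We turn to (a), and may assume $\dim Z_0\geq2$. By \eqref{eq.bounded} we have $\lambda_1(Z_0)=\lambda_1(\oZ_0)$. By \ref{R.FK} and Lemma \ref{lemma.vector}(2), this number is the eigenvalue of $\sigma_\mu$ on $\ov_0$, hence on $v_0$. In view of Lemma \ref{lemma.vector}(1) and \eqref{eq.tangent}, it suffices to prove that $\lambda_2(Z_0)<\lambda_1(Z_0)$.

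The transposes $R_n^t=b_n^t\cdots b_1^t$ form a strongly irreducible left random walk on $\oZ_0^*$. Let $f\in\oZ_0^*$ be a random unit vector, independent of $b$, whose direction follows an ergodic stationary measure of this walk. By \ref{R.breiman}, the matrices
$$
M_n=\frac{\|R_{n-1}^tf\|^2}{\|R_n^tf\|^2}\,{\textstyle\bigwedge^2}b_n^t\in\Endo({\textstyle\bigwedge^2}Z_0^*)
$$
form a stationary ergodic sequence, and $\log^+\|M_1\|$ is integrable. We have
$$
\|M_n\cdots M_1\|=\frac{\|R_n\|_{\wedge^2Z_0}}{\|R_n\|_{Z_0}^2}\cdot\frac{\|R_n\|_{Z_0}^2}{\|R_n^tf\|^2}.
$$
The first factor tends to $0$ almost surely, because all limit points of $R_n/\|R_n\|_{Z_0}$ have rank one by Lemma \ref{lemma.limits}. The second factor is bounded below, and it is almost surely bounded above by \eqref{eq.bounded} and \ref{R.BL}. So the top exponent of $(M_n)$ is $\lambda_2(Z_0)-\lambda_1(Z_0)$, and it is negative by \ref{R.BP}.
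\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.lyap}]
The eigenvalue property is Lemma \ref{lemma.vector}(1), and the description of $S$ is its definition. Put $\fq=\fg^{\geq0}(\sigma_\mu)+\fu_\mu$. Proposition \ref{prop.lower} gives $\fq\subset\fh$. We prove the reverse inclusion.

The adjoint representation on $Z=\fg/\fu_\mu$ is trivial on $U_\mu$, hence integrable. Let $r$ be the number of its non-negative Lyapunov exponents, and $\Sigma$ their sum. By Lemma \ref{lemma.vector}(1), $\fq/\fu_\mu$ is the only $\sigma_\mu$-invariant subspace of dimension $r$ on which $\sigma_\mu$ has trace $\Sigma$.

The products $R_n^{-1}=b_n^{-1}\cdots b_1^{-1}$ form a cocycle over $T$ with exponents $-\lambda_i(Z)$. By Oseledets' theorem,
$$
D(b)=\{z\in Z:\lim\tfrac1n\log\|R_n^{-1}z\|\leq0\}
$$
has dimension $r$, it satisfies $D(b)=b_1D(Tb)$, and the volume growth rate of $R_n^{-1}$ on it is $-\Sigma$. Apply Proposition \ref{prop.hull} to the Dirac masses at the lines $\bigwedge^rD(b)$. We find that $D(b)=\xi(b)D_0$ for an $H$-invariant subspace $D_0$. Moreover, with $x=\bigwedge^rD_0$, the measure $\nu_x$ is the law of $\bigwedge^rD(b)$.

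Since $b_1$ is independent of $D(Tb)$, the number $\alpha(\nu_x)$ is the mean logarithmic Jacobian of $b_1:D(Tb)\to D(b)$. Birkhoff's theorem, applied to the inverse maps, shows that it equals $\Sigma$. By Lemma \ref{lemma.vector}(2), the trace of $\sigma_\mu$ on $D_0$ is $\Sigma$. Hence $D_0=\fq/\fu_\mu$, and $H$ normalizes $\fq$.

As $\sigma_\mu\in\fq$, every $X\in\fh$ satisfies $[\sigma_\mu,X]\in\fq$. But $\operatorname{ad}\sigma_\mu$ is invertible on $\fg/\fq$. So $X\in\fq$.
\end{proof}

\subsection{Some consequences}

\begin{proof}[Proof of Corollary \ref{cor.lyap}]
Hypothesis \eqref{M} holds. With the notation of Theorem \ref{thm.lift}, Lemma \ref{lemma.vector}(2) gives $\alpha(\onu)=d\chi(\sigma_\mu)$.

(1) Suppose that a lift exists. Take $x$ as in Lemma \ref{lemma.goodlift} and put $W'=V_x$. This space is integrable by Proposition \ref{prop.lower}. By Lemma \ref{lemma.top}, the largest eigenvalue of $\sigma_\mu$ on $W'$ is $\alpha(\onu)$, and its eigenspace $E_x$ meets $W$ trivially. Lemma \ref{lemma.vector}(1) gives $\lambda_1(W'\cap W)<\alpha(\onu)$.

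Conversely, let $W'$ be as in the statement. As $\sigma_\mu$ is diagonalizable, there is $v\in W'$ with $q(v)=\ov$ and $\sigma_\mu v=\alpha(\onu)v$. For $X\in\fs$, the vector $Xv-d\chi(X)v$ lies in $W'\cap W$, where all eigenvalues of $\sigma_\mu$ are less than $\alpha(\onu)$. On the other hand, $X\in\fg^{\geq0}(\sigma_\mu)+\fu_\mu$ and $\fu_\mu W'=\{0\}$. So this vector is a sum of eigenvectors with eigenvalues at least $\alpha(\onu)$, and it must vanish. Since $S$ is Zariski-connected, $v\in V^\chi$. Theorem \ref{thm.lift} provides a lift.

(2) If $w\in W^\chi$ is non-zero, then $\nu_{\R w}$ is an ergodic measure on $P(W)$ with cocycle average $d\chi(\sigma_\mu)=\alpha(\onu)$. So the hypothesis forces $W^\chi=\{0\}$.

(3) If a lift exists, then $U_\mu$ acts trivially on $W$ and on the space $W'$ of (1). Hence $W+W'=q^{-1}(V_{\onu})$ is integrable. For the converse, apply (1) with $W'=q^{-1}(V_{\onu})$. Uniqueness follows from (2).
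\end{proof}

\section{Stationary measures on algebraic homogeneous spaces}\label{sec.homogeneous}

The following statement should be compared with \cite[Theorem 6.1]{AS1} and \cite[Corollary 1.6]{AS2}, both of which assume \eqref{eq.moment}.

\begin{theorem}\label{thm.homogeneous}
Let $G'$ be a real algebraic group, $R<G'$ an algebraic subgroup and $\mu$ any probability measure on $G'$. Let $S<H<G<G'$ be the groups attached to $\mu$. Then the ergodic stationary probability measures on $G'/R$ are in bijection with the $H$-orbits in $(G'/R)^S$.

If $\mu$ is Zariski-dense in $G'$, then $G'/R$ carries a stationary probability measure if and only if $R$ contains a conjugate of $S$. This measure is unique, and it is the almost sure limit of the empirical measures from every starting point.
\end{theorem}

\begin{proof}
By \ref{G.orbits}, $G'/R$ is a $G$-invariant locally closed subset of some $P(Z)$. It is a single $G$-orbit when $G=G'$. Apply Theorem \ref{thm.main} and Proposition \ref{prop.equi}.
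\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.sl2}]
Here $G=\SL_2(\C)\ltimes\C^2$. After conjugating $H$, an adapted element has the form $\sigma=\operatorname{diag}(\tau,-\tau)$ with $\tau\geq0$. So $H$ contains $Q\ltimes\C e_1$, where $Q<\SL_2(\C)$ is the upper triangular group. Since $H$ has a solvable cocompact normal subgroup, its linear part is a proper subgroup of $\SL_2(\C)$, hence equals $Q$. Therefore $H=Q\ltimes D$ for a $Q$-invariant real subspace $D\supset\C e_1$. This means that $D=\C e_1$ or $D=\C^2$. We have $S=Q_s\ltimes D$, where $Q_s$ consists of the elements of $Q$ with real diagonal.

If $D=\C^2$, then $S$ preserves no proper affine subspace, and we are in case (b). Suppose that $D=\C e_1$. An affine subspace preserved by $\operatorname{diag}(2,\frac12)$ contains $0$. So the $S$-invariant affine subspaces are the real linear subspaces containing $\C e_1$. There is none of dimension $0$ or $1$, and exactly one of dimension $2$. Those of dimension $3$ form a circle, on which the elements $\operatorname{diag}(e^{i\theta},e^{-i\theta})$ of $H$ act transitively. By Theorem \ref{thm.homogeneous}, we are in case (a).

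Finally, suppose that the linear part has a finite first moment, so that \eqref{M} holds. We may take $\sigma=\sigma_\mu$, and $\tau>0$ since $H\neq G$. By irreducibility, $U_\mu$ is $\{0\}$ or $\C^2$. By \eqref{eq.integrable}, it is $\{0\}$ exactly when $\int\log^+\|t\|\,d\mu<\infty$. Theorem \ref{thm.lyap} gives $D=\C e_1+U_\mu$, which proves the last claim.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AG} R.~Aoun and Y.~Guivarc'h. Random matrix products when the top Lyapunov exponent is simple. \emph{J. Eur. Math. Soc.} 22, 2020.

\bibitem{AS1} R.~Aoun and C.~Sert. Stationary probability measures on projective spaces 1: block-Lyapunov dominated systems. arXiv:2202.08014.

\bibitem{AS2} R.~Aoun and C.~Sert. Stationary probability measures on projective spaces 2: the critical case. arXiv:2305.02879.

\bibitem{arnold} L.~Arnold. \emph{Random dynamical systems}. Springer, 1998.

\bibitem{BDL} U.~Bader, B.~Duchesne and J.~L\'ecureux. Almost algebraic actions of algebraic groups and applications to algebraic representations. arXiv:1411.5327.

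\bibitem{BF} U.~Bader and A.~Furman. Boundaries, rigidity of representations, and Lyapunov exponents. \emph{Proceedings of the ICM}, 2014. arXiv:1404.5107.

\bibitem{BB} Y.~Benoist and C.~Bru\`ere. Recurrence on affine Grassmannians. arXiv:1703.10816.

\bibitem{BQ} Y.~Benoist and J.-F.~Quint. Random walks on projective spaces. \emph{Compos. Math.} 150, 2014.

\bibitem{BQbook} Y.~Benoist and J.-F.~Quint. \emph{Random walks on reductive groups}. Springer, 2016.

\bibitem{borel} A.~Borel. \emph{Linear algebraic groups}, second edition. Springer, 1991.

\bibitem{BL} P.~Bougerol and J.~Lacroix. \emph{Products of random matrices with applications to Schr\"odinger operators}. Birkh\"auser, 1985.

\bibitem{BP} P.~Bougerol and N.~Picard. Strict stationarity of generalized autoregressive processes. \emph{Ann. Probab.} 20, 1992.

\bibitem{CGP} B.~Conrad, O.~Gabber and G.~Prasad. \emph{Pseudo-reductive groups}, second edition. Cambridge University Press, 2015.

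\bibitem{furstenberg} H.~Furstenberg. Noncommuting random products. \emph{Trans. Amer. Math. Soc.} 108, 1963.

\bibitem{FK} H.~Furstenberg and Y.~Kifer. Random matrix products and measures on projective spaces. \emph{Israel J. Math.} 46, 1983.

\bibitem{GM} C.~M.~Goldie and R.~A.~Maller. Stability of perpetuities. \emph{Ann. Probab.} 28, 2000.

\bibitem{GR85} Y.~Guivarc'h and A.~Raugi. Fronti\`ere de Furstenberg, propri\'et\'es de contraction et th\'eor\`emes de convergence. \emph{Z. Wahrsch. Verw. Gebiete} 69, 1985.

\bibitem{GR07} Y.~Guivarc'h and A.~Raugi. Actions of large semigroups and random walks on isometric extensions of boundaries. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 40, 2007.

\bibitem{hennion} H.~Hennion. Loi des grands nombres et perturbations pour des produits r\'eductibles de matrices al\'eatoires ind\'ependantes. \emph{Z. Wahrsch. Verw. Gebiete} 67, 1984.

\bibitem{vervaat} W.~Vervaat. On a stochastic difference equation and a representation of non-negative infinitely divisible random variables. \emph{Adv. in Appl. Probab.} 11, 1979.

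\bibitem{zimmer} R.~J.~Zimmer. \emph{Ergodic theory and semisimple groups}. Birkh\"auser, 1984.

\end{thebibliography}

\end{document}
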